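\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\pd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}
\title[Hamiltonian structures and equivariant Gromov--Witten theory]
{Hamiltonian structures of semi-simple cohomological field theories and equivariant Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all local and weakly non-local Hamiltonian structures of the Dubrovin--Zhang hierarchy of an arbitrary semi-simple cohomological field theory. No Euler vector field is assumed. The structures are pairwise compatible and correspond bijectively to Givental's Virasoro operators. The non-local part of a structure is the second order part of its Virasoro operator. It follows that every such hierarchy is bi-Hamiltonian, that the dispersionless limit of the pencil and the genus 0 theory determine all genera, and that the second bracket of Dubrovin and Zhang has an equivariant deformation. We also characterize the theories which have two local Hamiltonian structures. For the equivariant bi-graded Toda hierarchy the deformed bracket is non-local and no local second bracket exists. This answers a question of Milanov and Tseng.
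\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda_{g,n}:H^{\otimes n}\to H^*(\Mbar_{g,n})$ be a semi-simple cohomological field theory (CohFT) of rank $N$ with unit $\one$. We do not assume that it is conformal, i.e., that it has an Euler vector field. The main examples are equivariant Gromov--Witten theories at numerical values of the equivariant parameters. The normalized idempotents $e_1,\dots,e_N$ form an orthonormal basis of $H$, and we write $\one=\sum_i\Delta_i^{-1/2}e_i$. The total ancestor potential is
\[
\A(\bt)=\exp\Big(\sum_{g,n}\frac{\ep^{2g-2}}{n!}\int_{\Mbar_{g,n}}\Lambda_{g,n}\big(\bt(\psi_1),\dots,\bt(\psi_n)\big)\Big),
\qquad \bt=\sum_{i,a}t^i_ae_iz^a .
\]
By the theorem of Givental and Teleman \cite{G2,Te} (we follow the conventions of \cite{PPZ}), $\Lambda$ is obtained from its degree 0 part by the action of a unique series $R(z)=1+R_1z+\cdots$ with $R(z)R(-z)^T=1$. In particular,
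\begin{equation}\label{givental}
\A(\bt)=\Big(e^{\ep^2V/2}\prod_{i=1}^N\mathcal D_{\rm pt}\big(\Delta_i^{1/2}\ep;\Delta_i^{1/2}\bt^i\big)\Big)\big(R^{-1}\bt+z\one-zR^{-1}\one\big).
\end{equation}
Here $\mathcal D_{\rm pt}$ is the Witten--Kontsevich tau-function and
\[
V=\sum V^{ij}_{ab}\frac{\pd^2}{\pd t^i_a\pd t^j_b},\qquad
\sum_{a,b\ge0}V_{ab}z_1^az_2^b=\frac{1-R^{-1}(z_1)R^{-1}(z_2)^T}{z_1+z_2}.
\]

For $h\in H[[z]]$ let $\pd_h$ be the derivative in the direction $h$. Put $\pd=\pd_x=\pd_\one$ and $w_\al=\ep^2\pd_x\pd_{e_\al}\log\A$. There are unique formal series $\Omega_{h,h'}$ such that
\[
\ep^2\pd_h\pd_{h'}\log\A=\Omega_{h,h'}(w,\ep w_x,\ep^2w_{xx},\dots),
\]
see \cite{BPS}. The \emph{Dubrovin--Zhang hierarchy} of $\Lambda$ consists of the commuting flows $\pd_hw=X_h$, where $(X_h)_\al=\pd_x\Omega_{h,e_\al}$. Its conserved quantities are $\Theta_h=\int\Omega_{\one,h}\,dx$. The power of $\ep$ can be recovered by counting derivatives, so we usually put $\ep=1$. A \emph{differential polynomial} is then a formal series in the variables $\pd^nw_\al$, and we assign to $\pd^n w_\al$ the weight $n+2$.

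An $N\times N$ matrix operator is \emph{local} if it has the form $\sum_{j\ge0}P_j\pd^j$, where the entries of $P_j$ are differential polynomials. It is \emph{weakly non-local} (cf. \cite{MN}) if it is the sum of a local operator and an expression $\sum_sY_s\pd^{-1}Y'_s$. Here $Y_s$ and $Y_s'$ are vectors of differential polynomials without constant terms, the weights of the summands tend to infinity, and $Y\pd^{-1}Y'$ is the matrix $(Y_\al\pd^{-1}Y'_\beta)$. A \emph{Hamiltonian structure} of the hierarchy is a weakly non-local Poisson operator preserved by all flows. The rules for computing with such operators are given in Appendix \ref{symbols}.

Put $\HH=H((z))$, $\HH_+=H[[z]]$ and $\HH_-=z^{-1}H[z^{-1}]$. Let $[\ ]_+$ be the projection to $\HH_+$ along $\HH_-$. For a diagonal matrix $f=\operatorname{diag}(f_1,\dots,f_N)$ with $f_i\in\C[[\la]]$ we define an operator on $\HH$ by
\begin{equation}\label{ell}
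\ell_f=R\,f(\la)\,z^{-1}R^{-1},\qquad \la=z^2\pd_z+\tfrac32z .
\end{equation}
We have $[z^{-1},\la]=1$, hence $[\ell_f,\ell_g]=\ell_{fg'-gf'}$. The quantizations of the $\ell_f$ are Givental's Virasoro operators \cite{G2}. Their second order parts are given by the maps $[\ell_f\,\cdot\,]_+:\HH_-\to\HH_+$. Our main result is the following.

\begin{theorem}\label{t1}
There is a linear isomorphism $f\mapsto K_f$ from the space of diagonal matrices over $\C[[\la]]$ onto the space of skew-symmetric weakly non-local operators preserved by all flows. It has the following properties.

{\rm(a)} Every $K_f$ is Poisson, and any two of them are compatible.

{\rm(b)} For all $h\in zH[[z]]$,
\begin{equation}\label{lenard}
K_f\,\frac{\delta\Theta_h}{\delta w}=X_{\ell_fh}.
\end{equation}

{\rm(c)} The operator $K_f-N_f$ is local, where
\begin{equation}\label{tail}
N_f=\sum_{\al=1}^N\sum_{a\ge0}(-1)^aX_{e_\al z^a}\,\pd^{-1}\,X_{[\ell_fe_\al z^{-a-1}]_+}.
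\end{equation}
The operator $K_f$ is local if and only if $\ell_f\HH_-\subset\HH_-$.
\end{theorem}

If $f(0)$ is invertible, then $\ell_f$ maps $zH[[z]]$ onto $H[[z]]$, so all flows are Hamiltonian with respect to $K_f$. Since $\ell_1=z^{-1}$, the operator $K_1$ is local. To describe the second structure, take a constant diagonal matrix $U$ and define $\rho(z)=\sum_{a\ge0}\rho_az^a$ by
\begin{equation}\label{rho}
R\,(z\pd_z+U/z)\,R^{-1}=z\pd_z+U/z+\rho(z).
\end{equation}

\begin{theorem}\label{t2}
{\rm(a)} The non-local part of $K_{\la+U}$ is
\[
\sum_{\al=1}^N\sum_{a,b\ge0}(-1)^aX_{e_\al z^a}\,\pd^{-1}X_{\rho_{a+b+1}e_\al z^b}.
\]
If $\Lambda$ is conformal and $U$ is the multiplication by the Euler vector field, then $K_1$ and $K_{\la+U}$ are local and coincide with the two brackets of Dubrovin and Zhang.

{\rm(b)} The genus $0$ part of $\Lambda$ and the dispersionless limit of $K_{\la+U}$ determine $\Lambda$ in all genera.

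{\rm(c)} If $\Lambda$ and $U$ depend holomorphically on parameters, then so do $K_1$ and $K_{\la+U}$.
\end{theorem}

Consider a projective orbifold with a torus action, and a semi-simple point of its quantum cohomology at which the equivariant theory converges for small values of the equivariant parameters. By (a) and (c), the pencil of Dubrovin and Zhang deforms to a pencil for the equivariant hierarchy. By (b), the deformed pencil still has the property on which the project of \cite{DZ} is based: its dispersionless limit fixes the higher genus theory. In general the deformation is not local. The next theorem says when two local structures exist.

\begin{theorem}\label{t3}
The $f$ for which $K_f$ is local form a Lie algebra of dimension at most $2N$. There is a local Hamiltonian structure not proportional to $K_1$ if and only if one of the following conditions holds.

{\rm(i)} For some non-scalar diagonal matrix $D$, the series $RDR^{-1}$ is a polynomial of degree $\le1$ in $z$.

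{\rm(ii)} For some $U$, the series $\rho(z)$ is independent of $z$.

{\rm(iii)} For some $c\ne0$ and some diagonal matrix $D\ne0$, the series
\[
(1-cz)^{1/2}\,R(z)\,D\,R\Big(\frac z{1-cz}\Big)^{-1}
\]
is a polynomial of degree $\le1$ in $z$.

The corresponding structures are $K_D$, $K_{\la+U}$ and $K_{De^{c\la}}$.
\end{theorem}

Finally, let $\CP_{k,m}$ be the projective line with orbifold points of orders $k$ and $m$, and let $\nu_0,\nu_1$ be the equivariant parameters. Milanov and Tseng \cite{MT} defined a semi-simple theory by the oscillating integrals of the equivariant mirror of $\CP_{k,m}$; the definition is recalled in Section \ref{mirror}. For co-prime $k$ and $m$ they proved that its potential is a tau-function of the equivariant bi-graded Toda hierarchy. They asked whether the second Hamiltonian structure of the extended bi-graded Toda hierarchy \cite{C} has an equivariant deformation, as a test of whether \cite{DZ} extends to equivariant quantum cohomology. For $k=m=1$, Getzler \cite{Ge} had found one Hamiltonian structure and had looked for a second one without success.

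\begin{theorem}\label{t4}
Let $k,m\ge1$, and let $U$ be the matrix of critical values of the mirror. Then $K_{\la+U}$ is a Hamiltonian structure of the equivariant hierarchy of $\CP_{k,m}$. It is holomorphic in $(\nu_0,\nu_1)$ and equals the second Dubrovin--Zhang bracket at $\nu_0=\nu_1=0$. If $\nu_0\ne\nu_1$, then every local Hamiltonian structure is a constant multiple of $K_1$.
\end{theorem}

Several cases of Theorem \ref{t1} were known. Locality of the first bracket was proved by Buryak, Posthuma and Shadrin \cite{BPS}. Locality of the second bracket of a conformal theory was conjectured in \cite{DZ} and proved by Liu, Wang and Zhang \cite{LWZ}; see also \cite{BR}. We do not use these two results. The higher structures of KdV were shown to be weakly non-local in \cite{EOR,MN}. In the dispersionless case, non-local terms built from commuting flows go back to Ferapontov \cite{F}, and they were computed for the reductions of the Benney system in \cite{GLR}. In rank one, the hierarchies with two local structures were classified by Buryak, Xu and Yang \cite{BXY}.

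The proof of Theorem \ref{t1} uses the multi-soliton series as a change of variables which makes all flows linear, an idea that goes back to \cite{Ro}. In the new variables the invariant operators are constant, so the Jacobi identity is automatic. It remains to locate the poles of their symbols in the original variables. A resonance argument in the style of \cite{ZS} reduces this to the terms of order at most 2 in $w$, and we compute these from the interaction of three solitons. Semi-simplicity is essential for the method, and we make no claim without it.

\section{Proof of Theorems \ref{t2} and \ref{t3}}

In this section we assume Theorem \ref{t1}. Part (c) of Theorem \ref{t2} is proved in Subsection \ref{families}.

\subsection{The second structure}
Since $\la z^{-1}=z\pd_z+\frac12$, we have
\[
\ell_{\la+U}=z\pd_z+\tfrac12+U/z+\rho(z).
\]
Thus $[\ell_{\la+U}e_\al z^{-a-1}]_+=\sum_{b\ge0}\rho_{a+b+1}e_\al z^b$, which gives the formula in (a).

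In the conformal case the homogeneity condition on $R$ (see \cite{Te,PPZ}) says that $\rho(z)$ is the Hodge grading operator $\mu$. So $K_{\la+U}$ is local, and \eqref{lenard} is the recursion satisfied by the second Dubrovin--Zhang bracket (see \cite{DZ,BRS}). A priori, that bracket is a series in $\ep$ of differential operators whose coefficients are formal functions of $w,\,w_x-\one,\,w_{xx},\dots$. Such a series is determined by the recursion. Indeed, evaluate the difference of two of them on the solution $w(\bt)$. Take the lowest term in $\ep$, and then the lowest term in the times other than $x$. This is a differential operator with coefficients in $\C[[x]]$. It annihilates the leading terms $e_\al x^a/a!$ of $\delta\Theta_{e_\al z^a}/\delta w$ for all $a\ge1$, so it vanishes. The same argument identifies $K_1$ with the first bracket. This proves (a).

Let us prove (b). The dispersionless flows $X^{[0]}_h$ depend only on the genus 0 theory. The lowest term of $X^{[0]}_{e_iz^a}$ is a non-zero multiple of $w_i^a\,\pd w_i\,e_i$. Suppose that an operator
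\[
\sum c^{ij}_{ab}\,X^{[0]}_{e_iz^a}\pd^{-1}X^{[0]}_{e_jz^b}
\]
is local and that not all coefficients vanish. Consider the terms with minimal $a+b$. The symbol of $w_i^a\pd w_i\,\pd^{-1}w_j^b\pd w_j$ has poles, and for fixed $a+b$ different values of $b$ give poles on different hyperplanes. These cannot cancel, which is a contradiction. Hence the dispersionless limit of $K_{\la+U}$ determines $\rho_a$ for $a\ge1$. It also determines $U$, since its value at $w=0$ is $U\pd$ (see \eqref{K0}).

By \cite{G1}, the genus 0 theory determines $R$ up to $R\mapsto Re^{d(z)}$, where $d(z)$ is diagonal and odd. Under this change $\rho$ becomes $\rho-R\,zd'(z)\,R^{-1}$. If $d\ne0$, this changes some $\rho_a$ with $a\ge1$. So $R$ is determined, and with it $\Lambda$. \qed

As another example, take $f=(\la+U)^2$ in the conformal case. Formula \eqref{tail} gives
\[
N_f=\sum_\al X_{e_\al}\pd^{-1}X_{(\mu^2-1/4)e_\al}.
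\]
So the third structure is local in all genera exactly when $\mu^2=1/4$. For KdV we recover the familiar term $-\frac14w_x\pd^{-1}w_x$.

\subsection{The local structures}
Put $\mathfrak g=\{f:\ell_f\HH_-\subset\HH_-\}$. This is a Lie algebra containing $1$, so it is stable under $f\mapsto f'$. If $f=D\la^n+O(\la^{n+1})$ with $n\ge2$ and $D_{ii}\ne0$, then
\[
\ell_f(e_iz^{-1})=D_{ii}\,(-\tfrac12)\cdot\tfrac12\cdots(n-\tfrac32)\,e_iz^{n-2}+O(z^{n-1}),
\]
which is not in $\HH_-$. Therefore $f\in\mathfrak g$ is determined by $f(0)$ and $f'(0)$, and $\dim\mathfrak g\le2N$.

Suppose that $\dim\mathfrak g\ge2$, and consider the action of $d/d\la$ on $\mathfrak g$. If it has an eigenvalue $c\ne0$, then $\mathfrak g$ contains some $De^{c\la}\ne0$. If it is nilpotent, then either its kernel contains a non-scalar constant $D$, or $f'=1$ for some $f\in\mathfrak g$, i.e., $f=\la+U$.

The conditions $D\in\mathfrak g$ and $\la+U\in\mathfrak g$ are (i) and (ii), since $\ell_D=RDR^{-1}z^{-1}$. For the remaining case put $\tilde z=z/(1-cz)$. We have $(e^{c\la}h)(z)=(1-cz)^{-3/2}h(\tilde z)$. As $h$ runs over $\HH_-$, the series $\tilde z^{-1}h(\tilde z)$ runs over $(1-cz)^2z^{-2}H[z^{-1}]$. Hence
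\[
\ell_{De^{c\la}}\HH_-=(1-cz)^{1/2}R(z)DR(\tilde z)^{-1}\,z^{-2}H[z^{-1}].
\]
This space lies in $\HH_-$ exactly when (iii) holds. Theorem \ref{t3} follows. \qed

\section{From KdV to solitons}

\subsection{The spectral parameter}
Let $\Sigma$ be the disjoint union of $N$ formal discs, called \emph{branches}, each with a coordinate $\zeta$. Let $p\mapsto\bar p$ be the involution $\zeta\mapsto-\zeta$, and put $\la=\zeta^2/8$. Define monomials $\varpi_a$, $a\in\mathbb Z$, by $\varpi_0=\zeta$ and $\pd_\la\varpi_a=\varpi_{a-1}$. Thus
\[
\varpi_a=\frac{\zeta^{2a+1}}{4^a(2a+1)!!}\quad(a\ge0),\qquad \varpi_{-1}=\frac4\zeta,\qquad \la\varpi_a=(a+\tfrac32)\varpi_{a+1}.
\]
We identify $\HH$ with the space of odd Laurent series on $\Sigma$ by sending $e_iz^a$ to $\varpi_a$ on the $i$-th branch and to $0$ on the other branches. Then $z^{-1}$ becomes $\pd_\la$, and the operator $\la$ of \eqref{ell} becomes multiplication by the function $\la$.

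For $h\in\HH$ let $\om_h$ be the function corresponding to $R^{-1}h$. The map $h\mapsto\om_h$ identifies $\HH_+$ with the odd power series on $\Sigma$, and
\begin{equation}\label{vf}
\om_{\ell_fh}=f(\la)\pd_\la\om_h ,
\end{equation}
where $f$ means $f_i$ on the $i$-th branch. The function $\xi:=\om_\one$ equals $\Delta_i^{-1/2}\zeta+O(\zeta^3)$ on the $i$-th branch, so it is another odd coordinate. We call it the \emph{momentum} and write points as $p=(i,\xi_p)$. We also put $I_i=\om_{e_iz^{-1}}$.

For $p$ on the $i$-th and $q$ on the $j$-th branch put
\[
A(p,q)=\Big(\frac{\zeta_p-\zeta_q}{\zeta_p+\zeta_q}\Big)^{2\delta_{ij}}e^{V(p,q)},\qquad V(p,q)=\sum_{a,b\ge0}V^{ij}_{ab}\,\varpi_a(\zeta_p)\varpi_b(\zeta_q).
\]
This function is symmetric, and $A(\bar p,q)=A(p,q)^{-1}$. Expanding in powers of $\zeta_p$, we have
\[
2\log\frac{\zeta_q-\zeta_p}{\zeta_q+\zeta_p}=-\sum_{a\ge0}(-1)^a\varpi_a(\zeta_p)\varpi_{-a-1}(\zeta_q).
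\]
Under our identification the right-hand side is $-1/(z_1+z_2)$. Adding $V$, we get $-R^{-1}(z_1)R^{-1}(z_2)^T/(z_1+z_2)$, that is,
\begin{equation}\label{logA}
\log A(p,q)=-\sum_\al\sum_{a\ge0}(-1)^a\om_{e_\al z^a}(p)\,\om_{e_\al z^{-a-1}}(q).
\end{equation}
In particular,
\begin{equation}\label{small}
A(p,q)=1-\zeta_pI_i(q)+O(\zeta_p^2).
\end{equation}
On each branch $A$ has a double pole along $q=\bar p$. Its leading coefficient
\[
\gamma(p):=\lim_{q\to\bar p}(\xi_p+\xi_q)^2A(p,q)=4\zeta^2\Big(\frac{d\xi}{d\zeta}\Big)^2e^{-V(p,p)}=4\xi^2+O(\xi^4)
\]
is an even series.

\subsection{Soliton solutions}
Let $p_1,\dots,p_n$ be points on arbitrary branches, with independent momenta $\xi_1,\dots,\xi_n$. Let $\K_n$ be the ring of meromorphic symbols of Appendix \ref{symbols}. In the algebra $\K_n[E_1,\dots,E_n]/(E_1^2,\dots,E_n^2)$, with the derivations $\pd_hE_s=\om_h(p_s)E_s$, put
\begin{equation}\label{tau}
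\tau=\sum_{S\subset\{1,\dots,n\}}\ \prod_{s\in S}E_s\prod_{s<s'\in S}A(p_s,p_{s'}).
\end{equation}

\begin{proposition}\label{solitons}
Put $w_\al=\pd_x\pd_{e_\al}\log\tau$. Then $\pd_h\pd_{h'}\log\tau=\Omega_{h,h'}(w,w_x,\dots)$ for all $h,h'\in\HH_+$. Moreover, all terms of $X_{e_\al z^a}$ have weight at least $2a+3$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the algebra of formal series in variables $F_J$, where $J$ runs over the multisets of at least two indices $(i,a)$. We give $F_J$ the weight $\sum_{(i,a)\in J}(2a+1)$. We say that a function $Z$ satisfies $P\in\mathcal P$ if $P$ vanishes after the substitution $F_J=\ep^{|J|}\pd_J\log Z$.

Let $\mathcal I_0\subset\mathcal P$ be the closed ideal of the equations of $N$ independent KdV hierarchies. These equations say that $F_J=0$ if $J$ involves two values of $i$. Otherwise they express $F_J$ as the standard polynomial, of the same weight, in the variables $u^i_n:=F_{(i,0)^{n+2}}$. We use two solutions $Z$ of $\mathcal I_0$:
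\begin{itemize}
\item the product in \eqref{givental}, translated by $z\one-zR^{-1}\one$. This is a solution by \cite{Ko}; the $\Delta_i$ drop out because the equations involve only $\ep\,\pd/\pd t^i_a$;
\item the KdV soliton tau-function \cite{MJD}, which is \eqref{tau} with $R=1$ and $\ep=1$.
\end{itemize}

For either solution put $Z_\theta=e^{\theta\ep^2V/2}Z$. Write $\mathsf a,\mathsf b$ for indices $(i,a)$. The heat equation for $Z_\theta$ gives
\[
\frac{d}{d\theta}F_J=\sum V^{\mathsf{ab}}F_{\mathsf a}F_{J\mathsf b}+\mathcal DF_J,
\]
where $\mathcal D$ is the derivation of $\mathcal P$ defined by
\[
\mathcal DF_J=\frac12\sum V^{\mathsf{ab}}\Big(F_{J\mathsf{ab}}+\sum_{\substack{J=J'\sqcup J''\\ J',J''\ne\emptyset}}F_{J'\mathsf a}F_{J''\mathsf b}\Big).
\]
It raises the weight, so $e^{-\theta\mathcal D}$ is an automorphism of $\mathcal P$. For $P\in\mathcal P$, the value $Y$ of $e^{-\theta\mathcal D}P$ on $Z_\theta$ satisfies the linear equation
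\[
\frac{dY}{d\theta}=\sum V^{\mathsf{ab}}F_{\mathsf a}\,\ep\pd_{\mathsf b}Y .
\]
So $Y=0$ if $Y|_{\theta=0}=0$. Therefore $Z_1$ satisfies the ideal $\mathcal I=e^{-\mathcal D}\mathcal I_0$.

All sums here converge, and every coefficient is polynomial in $\theta$. For the first solution, the coefficients of $\log Z_\theta$ are integrals over $\Mbar_{g,n}$, so for dimension reasons terms of large weight have large order in $(\bt,\ep)$. For the second solution, terms of large weight have large order in $\zeta$.

Now substitute $R^{-1}\bt$ for $\bt$. The first $Z_1$ becomes $\A$. The second becomes \eqref{tau}, after the factors $e^{V(p_s,p_s)/2}$ are absorbed in the $E_s$. The function $\pd_x^nw_\al$ corresponds to an element of $\mathcal P$ which, modulo $\mathcal I_0$, equals $\Delta_\al^{-(n+1)/2}u^\al_n$ plus terms of higher weight. The ideals $\mathcal I$ and $\mathcal I_0$ have the same leading terms. By successive approximation, every element of $\mathcal P$ is congruent modulo $\mathcal I$ to a series of at least the same weight in the $\pd_x^nw_\al$. Apply this to the element representing $\pd_h\pd_{h'}\log\A$. The resulting identity holds both for $\A$ and for $\tau$, and by uniqueness its right-hand side is $\Omega_{h,h'}$. The bound on the weight follows as well.
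\end{proof}

\subsection{The linearizing map}
Let $\Phi(p_1,\dots,p_n)\in H\otimes\K_n$ be the coefficient of $E_1\cdots E_n$ in the vector $w$ of Proposition \ref{solitons}. With $\vec\om=(\om_{e_1},\dots,\om_{e_N})^T$ we have
\[
\Phi(p_1,\dots,p_n)=\Big(\sum_s\xi_s\Big)\Big(\sum_s\vec\om(p_s)\Big)\,C(p_1,\dots,p_n),
\]
where $C$ is the coefficient of $E_1\cdots E_n$ in $\log\tau$. Writing $A_{pq}=A(p,q)$, the first coefficients are
\[
C(p)=1,\quad C(p,q)=A_{pq}-1,\quad C(p,q,r)=A_{pq}A_{pr}A_{qr}-A_{pq}-A_{pr}-A_{qr}+2 .
\]
These are the symbols of a map $w=\Phi(v)$, where $v=(v_1,\dots,v_N)$ has one component for each branch. The matrix with columns $\Phi(i,\xi)$ is $\xi^2$ times an invertible power series, so $\Phi$ is invertible among maps with meromorphic symbols. Proposition \ref{solitons} says that $\Phi$ carries the linear flows
\begin{equation}\label{linear}
\pd_hv_i=\om_h(i,\pd)\,v_i
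\end{equation}
to the flows $X_h$.

\begin{lemma}\label{Phi}
{\rm(a)} $\Phi(p,q)$ is a power series divisible by $\xi_p\xi_q$. If $p$ is on the $i$-th branch, then
$\Phi(p,q)=-\zeta_pI_i(q)\Phi(q)+O(\zeta_p^2)$.

{\rm(b)} If $p$ and $r$ are on different branches, then $\Phi(p,q,r)$ has no pole along $\xi_p+\xi_r=0$. If they are on the same branch, the pole is at most simple, with polar part
\[
\frac{\gamma(r)\,\pd_{\xi_r}\log A(q,r)}{\xi_p+\xi_r}\,\Phi(q).
\]
\end{lemma}

\begin{proof}
(a) If $p$ and $q$ are on the same branch, then $\vec\om(p)+\vec\om(q)$ is divisible by $\xi_p+\xi_q$, so the double pole of $A_{pq}$ cancels. The remaining claims follow from \eqref{small}.

(b) The pole comes only from the term $A_{pr}(A_{pq}A_{qr}-1)$. Since $\log A$ is odd in each argument,
\[
A_{pq}A_{qr}-1=(\xi_p+\xi_r)\,\pd_{\xi_r}\log A(q,r)+O\big((\xi_p+\xi_r)^2\big).
\]
At $p=\bar r$ the factor in front of $C(p,q,r)$ equals $\xi_q\vec\om(q)=\Phi(q)$.
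\end{proof}

\section{From solitons to Poisson brackets}

In this section we prove Theorem \ref{t1}. We write $K^{(n)}$ for the term of order $n$ in $w$ of an operator $K$. As in Appendix \ref{symbols}, its symbol depends on momenta $\xi_0,\dots,\xi_{n+1}$ with sum zero. Choose $h_0\in\HH_+$ such that $\om_{h_0}=\xi^3$ on all branches. Then $X_{h_0}=\pd^3w+O(w^2)$. The Lie derivative along the linear flow $\pd^3$ multiplies the symbol of $K^{(n)}$ by
\[
\pi=\xi_0^3+\xi_1^3+\cdots+\xi_{n+1}^3 .
\]

\subsection{The invariant operators}
Let $K$ be a skew-symmetric operator with meromorphic symbols which is preserved by all flows. Transport it to the variables $v$. It is then preserved by \eqref{linear}. Since $\pi\ne0$ for $n\ge1$, it is independent of $v$. Its symbol commutes with all the diagonal matrices $\om_h$, so it is diagonal. By skew-symmetry it is given by an odd Laurent series $\sigma$ on $\Sigma$. Conversely, every such $\sigma$ defines an invariant operator.

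The Schouten bracket of two constant operators is zero. Hence all invariant operators are Poisson and pairwise compatible.

In the variables $w$ we have
\[
K(\Phi(v))=\Phi'(v)\,\sigma(\pd)\,\Phi'(v)^\dagger .
\]
Let $v$ be the sum of the exponentials $E_s$ attached to $p_1,\dots,p_n$, and apply this operator to an exponential of momentum $\xi_0$. The coefficient of $E_1\cdots E_n$ is
\begin{equation}\label{master}
\sum_{S\sqcup S'=\{1,\dots,n\}}\ \sum_{i=1}^N\Phi(p,p_S)\,\sigma(p)\,\Phi(\bar p,p_{S'})^T,\qquad p=\Big(i,\ \xi_0+\sum_{s\in S'}\xi_s\Big).
\end{equation}

If $K$ is weakly non-local, then the symbol of $K^{(0)}$ is regular. By \eqref{master} with $n=0$, this means that $\xi^4\sigma$ is regular, and by parity $\sigma=O(\xi^{-3})$. Equivalently,
\begin{equation}\label{sigma}
\sigma=\frac{f(\la)}{\gamma}\,\frac{d\xi}{d\la}
\end{equation}
for a unique $f$. We define $K_f$ to be the operator given by \eqref{sigma}. On the $i$-th branch,
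\begin{equation}\label{sigma0}
\zeta^2\sigma=f_i(0)/\xi+O(\xi),
\end{equation}
and therefore
\begin{equation}\label{K0}
K_f^{(0)}=f(0)\,\pd+O(\pd^3).
\end{equation}
All symbols of $K_f$ are odd, so only even powers of $\ep$ occur.

Let us prove \eqref{lenard}. If $h\in zH[[z]]$, then $\om_h=O(\xi^3)$, so the linear term of $\Omega_{\one,h}$ is a total derivative. By Proposition \ref{solitons}, the symbols of the functional $\Theta_h\circ\Phi$ are the restrictions of
\[
\Big(\sum_s\xi_s\Big)\Big(\sum_s\om_h(p_s)\Big)\,C(p_1,\dots,p_n)
\]
to the hyperplane $\sum_s\xi_s=0$. The poles of $C$ lie on the hyperplanes $\xi_s+\xi_{s'}=0$. So the restriction vanishes unless $n=2$ and $p_2=\bar p_1$, in which case it equals $\gamma\,d\om_h/d\xi$. Thus the Hamiltonian flow of $\Theta_h\circ\Phi$ is the linear flow with symbol
\[
\sigma\gamma\,\frac{d\om_h}{d\xi}=f(\la)\pd_\la\om_h=\om_{\ell_fh}.
\]
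This proves \eqref{lenard}. It remains to prove part (c) of Theorem \ref{t1}, which also shows that every $K_f$ is weakly non-local.

\subsection{The variation of the phase shift}
Put
\begin{equation}\label{T}
\T_f(q,r)=\big((f\pd_\la)_q+(f\pd_\la)_r\big)\log A(q,r)+\sum_{i=1}^Nf_i(0)\,I_i(q)I_i(r).
\end{equation}

\begin{lemma}\label{Tlemma}
$\T_f$ is a symmetric power series, and
\[
\T_f(q,r)=-\sum_\al\sum_{a\ge0}(-1)^a\om_{e_\al z^a}(q)\,\om_{[\ell_fe_\al z^{-a-1}]_+}(r).
\]
\end{lemma}

\begin{proof}
If $q$ and $r$ are on the same branch, the vector field in \eqref{T} is tangent to the divisors $\zeta_q=\pm\zeta_r$. So there are no poles along these divisors. Let $q$ be on the $i$-th branch. Along $\zeta_q=0$ the first term of \eqref{T} has polar part $-4f_i(0)I_i(r)/\zeta_q$, by \eqref{small}. The second term has the opposite polar part, because $I_j(q)=4\delta_{ij}/\zeta_q+O(\zeta_q)$. By symmetry there is no pole along $\zeta_r=0$ either. So $\T_f$ is regular.

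Now expand \eqref{T} in powers of $\zeta_q$, using \eqref{logA}. By \eqref{vf}, the derivative in $r$ contributes
\[
-\sum(-1)^a\om_{e_\al z^a}(q)\,\om_{\ell_fe_\al z^{-a-1}}(r).
\]
In the other two terms each coefficient has the form $\om_h(r)$ with $h\in\HH_-$. The total is regular in $r$, so it does not change when we apply $[\ ]_+$ in this variable.
\end{proof}

The sum \eqref{tail} converges by Proposition \ref{solitons}, and it has no terms of order $0$ or $1$ in $w$. By Lemma \ref{Tlemma}, the symbol of $N_f^{(2)}$, evaluated on $\Phi(q)$ and $\Phi(r)$, is
\begin{equation}\label{N2}
-\frac{\T_f(q,r)}{\xi_0+\xi_r}\,\Phi(q)\Phi(r)^T+(q\leftrightarrow r).
\end{equation}

\subsection{The location of the poles}
Put $L=K_f-N_f$. We have to show that all symbols of $L$ are regular.

\begin{lemma}\label{poles}
Suppose that $L^{(j)}$ is regular for all $j<n$. If $n\ge3$, then $L^{(n)}$ is regular. If $n=2$, then $L^{(2)}$ can have poles only along $\xi_1+\xi_2=0$, $\xi_0+\xi_1=0$ and $\xi_0+\xi_2=0$.
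\end{lemma}

\begin{proof}
Let $X=X_{h_0}$ and let $X_*$ be its linearization. The Lie derivative of an operator is $\mathcal L_XK=X(K)-X_*K-KX_*^\dagger$. Let $Y$ and $Y'$ be flows of the hierarchy. They commute with $X$, so $X(Y)=X_*(Y)$ and $X(Y')=X_*(Y')$. Modulo local operators,
\[
X_*\circ Y\pd^{-1}Y'\equiv X_*(Y)\,\pd^{-1}Y',\qquad Y\pd^{-1}Y'\circ X_*^\dagger\equiv Y\pd^{-1}X_*(Y').
\]
Hence $\mathcal L_X(Y\pd^{-1}Y')$ is local. Since $\mathcal L_XK_f=0$, the operator $\mathcal L_XL$ is local.

The term of order $n$ of $\mathcal L_XL$ is $\pi L^{(n)}$ plus an expression in the $L^{(j)}$, $j<n$, and the coefficients of $X$. By assumption this expression is regular, so $\pi L^{(n)}$ is regular.

A pole of $L^{(n)}$ lies on a hyperplane $\sum_{s\in S}\xi_s=0$, where $S$ is a proper non-empty subset of $\{0,\dots,n+1\}$. On this hyperplane the momenta in $S$ and those in its complement are independent, and each group has sum zero. The sum of the cubes of three or more momenta with sum zero does not vanish identically. So $\pi$ vanishes on the hyperplane only if both $S$ and its complement have at most two elements. The lemma follows.
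\end{proof}

\subsection{The terms of order at most 2}
The symbol of $L^{(0)}=K_f^{(0)}$ is regular by construction.

\smallskip
\emph{Order 1.} Let $q$ be on the $j$-th branch. By \eqref{master}, the symbol of $L^{(1)}=K_f^{(1)}$ evaluated on $\Phi(q)$ is
\[
\sum_i\Phi(p,q)\sigma(p)\Phi(\bar p)^T\Big|_{\xi_p=\xi_0}+\sum_i\Phi(p)\sigma(p)\Phi(\bar p,q)^T\Big|_{\xi_p=\xi_0+\xi_q}.
\]
We have $\sigma=O(\xi^{-3})$ and $\Phi(p)=O(\xi^2)$. By Lemma \ref{Phi}(a), both sums are power series divisible by $\xi_q$. The coefficient of $\zeta_q$ in the total is
\[
-\sum_i\big(I_j(p)+I_j(\bar p)\big)\,\Phi(p)\sigma(p)\Phi(\bar p)^T=0 .
\]
So the total is divisible by $\xi_q^2$. The matrix with columns $\Phi(j,\xi_q)$ is $\xi_q^2$ times an invertible one, hence $L^{(1)}$ is regular.

\smallskip
\emph{Order 2.} For two points $q,r$, the expression \eqref{master} equals
\[
K_f^{(2)}\big(\Phi(q),\Phi(r)\big)+K_f^{(1)}\big(\Phi(q,r)\big),
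\]
and the second summand is regular. The matrices formed by $\Phi(q)$ and by $\Phi(r)$ are invertible at a generic point of each of the three hyperplanes of Lemma \ref{poles}. So it is enough to compare the polar parts of \eqref{master} and \eqref{N2} along these hyperplanes. The four terms of \eqref{master} are
\begin{align*}
{\rm(I)}&\quad \textstyle\sum_i\Phi(p,q,r)\,\sigma(p)\,\Phi(\bar p)^T, &&\xi_p=\xi_0,\\
{\rm(II)}&\quad \textstyle\sum_i\Phi(p)\,\sigma(p)\,\Phi(\bar p,q,r)^T, &&\xi_p=\xi_0+\xi_q+\xi_r,\\
{\rm(III)}&\quad \textstyle\sum_i\Phi(p,q)\,\sigma(p)\,\Phi(\bar p,r)^T, &&\xi_p=\xi_0+\xi_r,
\end{align*}
and the term (IV) obtained from (III) by exchanging $q$ and $r$.

Along $\xi_q+\xi_r=0$ only (I) and (II) can have poles, and only when $q$ and $r$ are on the same branch. By Lemma \ref{Phi}(b), the sum of their polar parts is
\[
\frac{\gamma(q)}{\xi_q+\xi_r}\sum_i\pd_{\xi_q}\big(\log A(p,q)+\log A(\bar p,q)\big)\,\Phi(p)\sigma(p)\Phi(\bar p)^T=0 .
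\]
The expression \eqref{N2} has no pole there either.

Next consider the hyperplane $s:=\xi_0+\xi_r=0$. The term (IV) has no pole along it. By \eqref{sigma} we have $\gamma\sigma\pd_\xi=f\pd_\la$. In (I) the pole occurs at $p=\bar r$, and $\xi_p+\xi_r=s$. Since $\sigma$ is odd, the polar part is
\[
-\frac1s\,(f\pd_\la)_r\log A(q,r)\ \Phi(q)\Phi(r)^T .
\]
In (II) the pole occurs at $p=q$, and $\xi_{\bar p}+\xi_q=-s$. The polar part is
\[
-\frac1s\,(f\pd_\la)_q\log A(q,r)\ \Phi(q)\Phi(r)^T .
\]
In (III) we have $\xi_p=s$, and every branch contributes. By Lemma \ref{Phi}(a) and \eqref{sigma0}, the polar part is
\[
-\frac1s\sum_if_i(0)\,I_i(q)I_i(r)\ \Phi(q)\Phi(r)^T .
\]
The sum of the three is $-\T_f(q,r)\Phi(q)\Phi(r)^T/s$, which is the polar part of \eqref{N2}. The hyperplane $\xi_0+\xi_q=0$ is treated by exchanging $q$ and $r$. Hence $L^{(2)}$ is regular.

\smallskip
By Lemma \ref{poles} and induction, $L$ is local. If $\ell_f\HH_-\subset\HH_-$, then $N_f=0$ and $K_f$ is local. Otherwise $\T_f\ne0$ by Lemma \ref{Tlemma}, so $K_f^{(2)}$ has a pole. Theorem \ref{t1} is proved. \qed

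\subsection{Dependence on parameters}\label{families}
All denominators in the construction of $K_f$ are products of fixed linear forms. The coefficients of the numerators are polynomials in $\Delta_i^{\pm1/2}$ and in the coefficients of $R$ and $f$. So to prove Theorem \ref{t2}(c) it is enough to check that $R$ depends holomorphically on the parameters.

The flows $X_h$ do, since their coefficients are polynomials in the correlators of $\Lambda$. By \eqref{linear}, the functions $\om_h(i,\xi)$ are the eigenvalues of the symbol of the linear part of $X_h$. For generic $h\in H$ the leading term of this symbol has simple spectrum, so these eigenvalues are holomorphic in the parameters. The identity $\pd_\la\om_{z\one}=\xi$ recovers $\la$, and hence $\zeta$, as a function of $\xi$. The expansions of the $\om_{e_\al}$ in the basis $\varpi_a$ then give $R^{-1}$. \qed

\section{The equivariant mirror model of $\CP_{k,m}$}\label{mirror}

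\subsection{Periods}
Put $N=k+m$ and $\nu=\nu_0-\nu_1$. The mirror of \cite{MT} is a function
\[
W(y)=W_0(y)-\nu\log y,\qquad y\in\C^*,
\]
where $W_0=y^k+\cdots+(Q/y)^m$ is a Laurent polynomial and $Q\ne0$. We assume that $W$ has $N$ non-degenerate critical points $y_i$, with critical values $u_i$. The vector $e_l$ is represented by a Laurent polynomial $\phi_l$, with exponents between $-m$ and $k$, which vanishes at $y_j$ for $j\ne l$ and not at $y_l$. The theory is defined by \eqref{givental}, where $R$ is given by the stationary phase expansion along the Lefschetz thimbles $B_i$:
\begin{equation}\label{osc}
(-2\pi z)^{-1/2}\int_{B_i}e^{W/z}\phi_l\,\frac{dy}y\ \sim\ R(z)_{li}\,e^{u_i/z}.
\end{equation}
The Lax form of its hierarchy is given in \cite[Appendix B]{MT}. The coefficients of the Lax operator and the $w_\al$ are expressed through each other by the usual 2-Toda formulas for the tau-function. Such a change of variables does not affect locality.

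The series $R$ is holomorphic in $(\nu_0,\nu_1)$. At $\nu_0=\nu_1=0$ the family $W$ is quasi-homogeneous, so the theory is conformal and $U=\operatorname{diag}(u_i)$ is the multiplication by the Euler vector field. Thus Theorem \ref{t2} gives all claims of Theorem \ref{t4} except the last one. From now on $\nu\ne0$.

Fix $i$, and let $y_\pm(\la)$ be the two solutions of $W(y)=u_i+\la$ near $y_i$. Since $R^{-1}(z)=R(-z)^T$, on the $i$-th branch we have
\[
I_l=\sum_b(-1)^b(R_b)_{li}\,\varpi_{b-1}.
\]
The Laplace transform $\int_0^\infty e^{\la/z}\varpi_{b-1}\,d\la$ equals $(-z)^{b+1/2}$ times a non-zero constant independent of $b$. Comparing with \eqref{osc}, we find that $I_l$ is proportional to the difference of the values of $\phi_l/(yW')$ at $y_+$ and $y_-$. This rational function has only one pole, a simple one at $y_l$. Hence, on the $i$-th branch,
\begin{equation}\label{periods}
I_l=g_l(y_+)-g_l(y_-),\qquad g_l(y)=\frac{c_l}{y-y_l},\quad c_l\ne0 .
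\end{equation}

\begin{lemma}\label{indep}
The functions $y_+$ and $y_-$ are algebraically independent.
\end{lemma}

\begin{proof}
Otherwise they are meromorphic functions on a compact Riemann surface, on which
\[
\nu\,d\log(y_+/y_-)=d\big(W_0(y_+)-W_0(y_-)\big).
\]
The right-hand side has no residues, so $y_+/y_-$ is constant. Its value at $\la=0$ is $1$, but $y_+\ne y_-$.
\end{proof}

Thus $\pd_\la$ acts on the field of rational functions $\C(y_+,y_-)$ as the derivation
\[
\nabla=\frac1{W'(y_+)}\frac{\pd}{\pd y_+}+\frac1{W'(y_-)}\frac{\pd}{\pd y_-}.
\]

\subsection{Proof of Theorem \ref{t4}}
Suppose that $K_f$ is local. Then $\ell_f(e_lz^{-1})$ lies in $\HH_-$, and its leading term is $f_l(0)e_lz^{-2}$. By \eqref{vf} there are constants $b_{lj}$ such that, on the $i$-th branch,
\begin{equation}\label{ode}
\big(f_i(\la)-f_l(0)\big)\,\pd_\la I_l=\sum_jb_{lj}I_j .
\end{equation}
By Theorem \ref{t3}, it is enough to exclude $f=D$, $f=\la+U$ and $f=De^{c\la}$, where now $U$ is an arbitrary diagonal matrix.

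Let $f=D$, and choose $i,l$ with $D_{ii}\ne D_{ll}$. By \eqref{periods} and \eqref{ode}, the rational function
\[
G=(D_{ii}-D_{ll})\,g_l'/W'-\sum_jb_{lj}g_j
\]
satisfies $G(y_+)=G(y_-)$. By Lemma \ref{indep} it is constant. But it has a triple pole at $y_l$, a contradiction.

In the other two cases choose $i$ with $f_i\ne0$. Equation \eqref{ode} with $l=i$ shows that $f_i(\la)$ is a rational function $P(y_+,y_-)$. It satisfies $\nabla P=1$ or $\nabla P=cP$, respectively. Expand $P$ at $y_+=\infty$:
\[
P=\sum_{n\le n_0}P_n(y_-)\,y_+^n,\qquad P_{n_0}\ne0,
\]
where the $P_n$ are rational. The first summand of $\nabla$ lowers the exponent of $y_+$ by at least $k\ge1$.

If $\nabla P=cP$, then $P_{n_0}'/P_{n_0}=cW'$. This is impossible, because $W'$ has a pole of order $m+1\ge2$ at $0$.

If $\nabla P=1$ and some $P_n$ is non-constant, then for the largest such $n$ the derivative $P_n'$ is a non-zero constant multiple of $W'$. If all $P_n$ are constant, then $P$ depends only on $y_+$ and $P'=W'$. Both are impossible, because $W'$ has residue $-\nu\ne0$ at $0$. The theorem follows. \qed

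\appendix
\section{The calculus of symbols}\label{symbols}

We use the symbolic method of Gelfand and Dickey \cite{GD}. Let $E_s$ be variables with $E_s^2=0$ and $\pd E_s=\xi_sE_s$; one may think of $E_s$ as an infinitesimal multiple of $e^{\xi_sx}$. The $n$-th \emph{symbol} of a differential polynomial is the coefficient of $E_1\cdots E_n$ in its value at $w=\sum_{s=1}^nb_sE_s$, $b_s\in H$. It is a multilinear form in the $b_s$ with values in $\C[[\xi_1,\dots,\xi_n]]$, symmetric under permutations of the pairs $(b_s,\xi_s)$. This correspondence is a bijection. The symbols of a functional are those of its density, restricted to $\sum\xi_s=0$.

The symbols of an operator are obtained in the same way, after applying the operator to one more exponential $b_0E_0$. It is convenient to put $\xi_{n+1}=-\xi_0-\cdots-\xi_n$. Then the $n$-th symbol is a function of $n+2$ momenta with sum zero, and taking the adjoint exchanges $\xi_0$ and $\xi_{n+1}$. An operator is local if and only if its symbols are \emph{regular}, i.e., power series.

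Let $\K_n$ be the ring obtained from $\C[[\xi_1,\dots,\xi_n]]$ by inverting the linear forms $\sum_{s\in S}\xi_s$, $S\ne\emptyset$. A symbol with values in such a ring is called \emph{meromorphic}. The ring of power series is factorial, so a meromorphic symbol is regular if it has no pole along any of these hyperplanes. The operator $\pd^{-1}$ acts as division by the total momentum of its argument. In this way weakly non-local operators have meromorphic symbols.

We allow arbitrary meromorphic symbols for maps and vector fields without constant terms, for functionals of order at least $2$, and for operators and trivectors. Composition, push-forward, Lie derivative and Schouten bracket are given in each order by finite sums over trees. Each internal edge of a tree carries the sum of a proper non-empty subset of the external momenta. Hence these operations are defined for meromorphic symbols, and a map is invertible as soon as its linear symbol is. The usual identities between these operations are identities between sums of trees, so they continue to hold. In particular, Lie derivatives and Schouten brackets commute with invertible maps.

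An operator is \emph{Poisson} if it is skew-symmetric and its Schouten bracket with itself vanishes. For local operators this is the usual Jacobi identity. For weakly non-local operators it is the Jacobi identity computed formally with $\pd^{-1}$; cf. \cite{MN,DK}.

\end{document}
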